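# Multivariate regression with Gaussian errors in variables: the rate $n^{-1/4}$ for almost every analytic function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study multivariate regression when the covariates are observed through Gaussian noise. Deconvolution rates are then slower than any power of $n$, even for analytic regression functions and a known noise law. We show that, over analytic classes, this slowness is a worst-case phenomenon. For almost every function analytic in a polyellipse, a moment estimator converges in sup-norm at the rate $n^{-1/4+o(1)}$, in every dimension. It uses one measurement per unit. It knows neither the covariance of the measurement error, nor the law of the regression error, nor the design density, which may be rough. The exponent $1/4$ is optimal even when all three are known. Linear estimators miss every polynomial rate almost everywhere, and every estimator does so on a residual set. The proof rests on a theorem about implicit polynomial equations for random analytic functions.

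**Primary subjects.** 62G08, 62G20.

## 1 Introduction

We observe $n$ independent copies $(W_i,Y_i)$ of
$$Y=m(X)+\varepsilon,\qquad W=X+\delta,$$
where $X\in\mathbb R^d$, $\delta\in\mathbb R^d$ and $\varepsilon\in\mathbb R$ are independent and unobserved. The target is $m$. This is the standard model for an imprecisely measured exposure, and Gaussian $\delta$ is its most common form (Meister, 2009).

The theory has two well-known weaknesses. The first is the rate. For ordinary smooth $\delta$ of known law and Gaussian $\varepsilon$, Chichignoud, Hoang, Pham Ngoc and Rivoirard (2016) obtain adaptive polynomial rates in any dimension. For Gaussian $\delta$, the minimax rates over Hölder classes are logarithmic (Fan and Truong, 1993). Analyticity does not cure this. When the design density $f_X$ and $mf_X$ are analytic in a strip, the rate of Comte and Taupin (2007) is still slower than any power of $n$, and such rates are optimal in density deconvolution (Butucea and Tsybakov, 2008). Jiang, Ma and Carroll (2018) state polynomial rates for a spline estimator, but their condition (D5) assumes that the singular values of the linearized problem stay away from zero.

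The second weakness is that the law of $\delta$ must be known or estimated from additional data. Schennach and Hu (2013) prove that the model is usually identified without such information, but their estimation theory treats parametric $m$. The nonparametric rates available under unknown supersmooth noise are logarithmic (Butucea and Matias, 2005; Gassiat, Le Corff and Lehéricy, 2022; Capitao-Miniconi, Gassiat and Lehéricy, 2023).

We address both weaknesses for almost every analytic function. Start from any function analytic on a cube and add an arbitrarily small Gaussian analytic perturbation. With probability one, the resulting $m$ can be estimated at the rate $n^{-1/4+o(1)}$, with the covariance of $\delta$ and the law of $\varepsilon$ unknown. That covariance is itself estimated at the rate $n^{-1/2+o(1)}$. The exponent $1/4$ is exact, and "almost every" cannot be replaced by "every".

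The mechanism is as follows. With known error laws, the moments $\mathbb E[X^\alpha m(X)^j]$ of degree $o(\log n/\log\log n)$ can be estimated at a nearly parametric rate. Deconvolution methods use only $j\le1$. They see $m$ through a polynomial of degree $D=o(\log n)$, with bias $e^{-cD}$. With $j\le J$ one can instead look for an equation $\Psi(x,m(x))\approx0$. Its $D^dJ$ coefficients can cancel all frequencies up to $DJ^{1/d}$, which may exceed $\log n$.

This count is classical in Hermite–Padé approximation and in the method of Bombieri and Pila (1989). It does not suffice, because the equation may have many clustered roots in $y$. We prove that, almost surely, there is an equation with a single, well-conditioned root at most points $x$. Its form also allows a contraction argument that recovers the unknown noise moments.

Several ingredients come from earlier work. Debiased moment matrices are used for algebraic sets of fixed degree by Usevich and Markovsky (2016) and González-Sanz et al. (2025), and moment matching for Gaussian mixtures by Wu and Yang (2020). Recovering a graph by minimizing a Christoffel–Darboux polynomial is due to Marx et al. (2021). Determinant bounds for random power series in one variable appear in Comte and Yomdin (2016). The symmetric pair in Theorem 4(ii) follows an idea of Genovese et al. (2012).

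Section 2 describes the estimators. Section 3 gives an oracle inequality, the rates and their optimality. Section 4 contains the proofs.

**Notation.** Let $Q=[-1,1]^d$. We write $\|\cdot\|_\infty$ for the sup-norm on $Q$, $\|\cdot\|_{\infty,Q_0}$ for the sup-norm on $Q_0$, and $|A|$ for the operator norm of a matrix. For $\alpha\in\mathbb N^d$, let $|\alpha|=\sum_l\alpha_l$, and let $T_\alpha(x)=\prod_lT_{\alpha_l}(x_l)$ be the Chebyshev polynomial. For $F=\sum F_{\alpha j}T_\alpha(x)y^j$, $h=\sum h_\alpha T_\alpha$ and $\rho\in(1,\infty)^d$, put
$$\|F\|=\sum|F_{\alpha j}|,\qquad \|h\|_\rho=\sum|h_\alpha|\rho^\alpha .$$
Both norms are submultiplicative, $\|h\|_\infty\le\|h\|$, and $\|T_k'\|=k^2$.

The space $\mathcal P_k$ consists of the polynomials of degree less than $k$ in each $x_l$, and $S_k$ truncates a Chebyshev series to $\mathcal P_k$. The space $\mathcal P_{k,j}$ consists of the polynomials of degree at most $j$ in $y$ with coefficients in $\mathcal P_k$.

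## 2 The estimation procedure

We make three assumptions.

- **(A1)** The density $f_X$ is bounded, vanishes outside $Q$, and is bounded away from zero on a cube $Q_0\subset Q$.
- **(A2)** $\delta=\delta^0+\Sigma^{1/2}Z$, where $Z$ is standard Gaussian, $\Sigma$ is positive semidefinite, and $\delta^0$ is independent of $Z$ with known law.
- **(A3)** $\mathbb E\varepsilon=0$, and $\mathbb E|\delta^0|^k+\mathbb E|\varepsilon|^k\le(Ck)^{Ck}$ for some $C$ and all $k\ge1$.

The main case is $\delta^0=0$ with $\Sigma$ unknown. No condition is imposed on characteristic functions.

For an integer $B\ge3$, set
$$r=B^{3d+1},\quad D=Br,\quad N=BD,\quad J=2B^d,\quad J^*=16BJ,\quad \zeta=e^{-D/\log B}.$$
The estimators use $B=\max(3,\lceil(\log n)^{2/(6d+5)}\rceil)$. Then
$$\zeta^B\le 1/n,\qquad D\log^2B=o\big((\log n)^{1-1/(6d+6)}\big).\tag{1}$$
We write $\Lambda_n(F)=n^{-1}\sum_iF(W_i,Y_i)$.

### 2.1 An explicit estimator for known error laws

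The operator $\mathcal NF(x,y)=\mathbb EF(x+\delta,y+\varepsilon)$ is unipotent on polynomials, hence invertible. Let $\mathbf t(x,y)$ be the vector of the basis functions $T_\alpha(x)y^j$ of $\mathcal P_{3D,J}$. The matrix
$$\hat M=\Lambda_n\big(\mathcal N^{-1}(\mathbf t\mathbf t^\top)\big)$$
is unbiased for $M=\mathbb E[\mathbf t\mathbf t^\top(X,m(X))]$. With $\lambda=n^{-1/2}e^{D\log^2B}$, put
$$\hat q=\mathbf t^\top(\hat M+2\lambda I)^{-1}\mathbf t,\qquad \check m(x)\in\arg\min_{|y|\le\log B}\hat q(x,y),\qquad \bar m\in\arg\min_{P\in\mathcal P_N}\int_{Q_0}|P-\check m| .$$
Minimizers are chosen measurably, and $\check m=0$ if $\hat M+2\lambda I$ is not positive definite. The procedure needs one matrix inversion of size polylogarithmic in $n$, minimizations of univariate polynomials, and a convex fit.

### 2.2 Moment matching for unknown error laws

**Definition 1.** A function $h$ belongs to $\mathcal G_B$ if

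- **(R1)** $\sum_\alpha|h_\alpha|e^{|\alpha|/\log B}\le\log B$;
- **(R2)** there are $v\in\mathcal P_r$ with $\|v\|=1$ and $\Psi\in\mathcal P_{3D,J}$ such that
$$\|\Psi-v\cdot(y-h)\|\le\zeta,\qquad \sup_{x\in Q}|\Psi(x,h(x))|\le\zeta^B .$$

Condition (R1) gives
$$\|h-S_kh\|\le e^{-k/\log B}\log B.\tag{2}$$
So an explicit polynomial of degree $D$ achieves an accuracy of about $\zeta$. Condition (R2) asks that an implicit equation of comparable degree achieve $\zeta^B$.

A *candidate* $\tilde\theta$ consists of a function $\tilde m\in\mathcal G_B$, an arbitrary law for $\tilde X$ on $Q$, a covariance matrix with $|\tilde\Sigma|\le B$, and a centered law for $\tilde\varepsilon$ with $\mathbb E|\tilde\varepsilon|^{J^*}\le e^{BJ^*}$. Let $\Lambda_{\tilde\theta}(F)$ be the expectation of $F(W,Y)$ in the model with these ingredients. Put $\mathcal V=\mathcal P_{10D,J^*}$ and
$$\|\Lambda\|_*=\sup\{|\Lambda(F)|:F\in\mathcal V,\ \|F\|\le1\}.$$

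We choose a candidate $\hat\theta$ that minimizes $\|\Lambda_{\tilde\theta}-\Lambda_n\|_*$ up to $1/n$. Since $\mathcal V$ has finite dimension, it can be chosen measurably from a countable family. Its regression function, covariance matrix and regression error variance are denoted by $\hat m$, $\hat\Sigma$ and $\hat s^2$. They depend only on the data and on the law of $\delta^0$.

## 3 Rates of convergence

Assumptions (A1)–(A3) are in force, and
$$\psi_n=n^{-1/4}\exp\big\{(\log n)^{1-1/(6d+6)}\big\}=n^{-1/4+o(1)}.$$
Let $\mathcal G$ be the set of functions $m$ that lie in $\mathcal G_B$ for all large $B$ and satisfy

- **(R3)** the functions $1$ and $\partial_km\,\partial_lm$, $k\le l$, are linearly independent.

For $d=1$, (R3) says that $m$ is not affine.

### 3.1 Oracle inequality and rates of convergence for known error laws

The estimator $\check m$ nearly solves every polynomial equation that $m$ nearly solves.

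**Theorem 1.** *Let $m$ be bounded and measurable. With probability tending to one, for all $\Psi\in\mathcal P_{3D,J}$,*
$$\int\Psi(x,\check m(x))^2f_X(x)\,dx\le\dim(\mathcal P_{3D,J})\Big(\int\Psi(x,m(x))^2f_X(x)\,dx+3\lambda\|\Psi\|^2\Big).$$
*If $m\in\mathcal G$, then $\mathbb P(\|\bar m-m\|_{\infty,Q_0}\le\psi_n)\to1$.*

We next show that $\mathcal G$ is large.

**Definition 2 (Anisotropic analytic classes).** For $\rho\in(1,\infty)^d$, let $\mathcal A_\rho$ be the Banach algebra of real functions with $\|h\|_\rho<\infty$. For $m_0\in\mathcal A_\rho$, $\tau>0$ and $\beta>d$, let $\Pi$ be the law on $\mathcal A_\rho$ of
$$m=m_0+\tau\sum_\alpha(1+|\alpha|)^{-\beta}\rho^{-\alpha}\xi_\alpha T_\alpha,\qquad \xi_\alpha\text{ i.i.d. }N(0,1).$$

Elements of $\mathcal A_\rho$ are analytic in a product of Bernstein ellipses. Every real function analytic near $Q$ belongs to some $\mathcal A_\rho$.

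**Theorem 2.** *For all $\rho$, $m_0$, $\tau$ and $\beta$, we have $\Pi(\mathcal G)=1$.*

The set $\mathcal G\cap\mathcal A_\rho$ is Borel, because (R1) and (R2) are closed conditions and (R3) is open. Since $m_0$ is arbitrary, this set is prevalent in the sense of Hunt, Sauer and Yorke (1992).

### 3.2 Rates of convergence for unknown error laws

Our main result is the following.

**Theorem 3.** *Let $m\in\mathcal G$, which holds for $\Pi$-almost every $m$. For every design and all error laws satisfying (A1)–(A3), every $q\ge1$ and all large $n$,*
$$\mathbb E\|\hat m-m\|_{\infty,Q_0}^q\le\psi_n^q,\qquad \mathbb E\big(|\hat\Sigma-\Sigma|+|\hat s^2-\operatorname{Var}\varepsilon|\big)^q\le\psi_n^{2q}.$$

**Remark 1.** For $d=1$ the two errors can be exchanged. Suppose that $m$ is strictly monotone, that $m^{-1}$ is the restriction of an element of $\mathcal G$, and that $m(X)$ satisfies (A1). Let $\varepsilon$ be Gaussian with unknown variance. Applied to $(Y,W)$, Theorem 3 estimates $m^{-1}$ at the rate $\psi_n$ when $\delta$ has an entirely unknown centered law with the moment growth in (A3).

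### 3.3 Optimality

**Theorem 4.** *Let $\delta\sim N(0,\Sigma)$ and $\varepsilon\sim N(0,s^2)$ be nondegenerate, and let $f_X$ be any density on $Q$. Let $\tilde m_n$ be any sequence of estimators, which may depend on $\Sigma$, $s$, $f_X$ and $\Pi$.*

*(i) We have*
$$\int\mathbb P_m\big(\|\tilde m_n-m\|_\infty\le n^{-1/4}(\log n)^{-\beta-1}\big)\,d\Pi(m)\to0.$$

*(ii) The set of $m$ such that $\mathbb E_m(\|\tilde m_n-m\|_\infty\wedge1)=O(n^{-c})$ for some $c>0$ is meagre in $\mathcal A_\rho$.*

*(iii) If $\tilde m_n(x)=\sum_iw_i(x;W_1,\dots,W_n)Y_i$, the set of $m$ such that $\mathbb E_m\|\tilde m_n-m\|_\infty=O(n^{-c})$ for some $c>0$ is $\Pi$-null.*

For Gaussian errors and $Q_0=Q$, Theorem 3 and part (i) identify the almost-everywhere exponent as $1/4$. It depends neither on $d$, nor on $\rho$, nor on whether $\Sigma$ and the law of $\varepsilon$ are known. Part (ii) shows that an exceptional set is unavoidable. Part (iii) covers kernel, local polynomial and wavelet ratio estimators whose tuning does not use the $Y_i$.

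**Remark 2.** These results are asymptotic, and we have not optimized the factor $n^{o(1)}$. We do not claim a fast algorithm for $\hat\theta$, or any improvement for functions of finite smoothness.

## 4 Proofs

Throughout, $B$ is large. The constants $c,C>0$ may depend on the true model and on $\Pi$, but not on $B$, $n$ or a candidate. We write $a\lesssim a'$ for $a\le B^{Cr}a'$. Since $BJ^*=32B^{d+2}\le r$ and $D=Br$, for any fixed $c,C$ we have
$$N^Ce^{CBJ^*}\lesssim1,\qquad B^{Cr}\le\zeta^{-c}.\tag{3}$$

We use two classical inequalities.

- **Carbery and Wright (2001, Theorem 8).** If $P\ne0$ is a real polynomial of total degree at most $k$, and $\xi$ has a log-concave density in any dimension, then $\mathbb P(|P(\xi)|\le t^k\|P(\xi)\|_{L^2})\le Ckt$ for $t>0$, with $C$ absolute.
- **Markov's inequality for derivatives.** It implies that, for a fixed cube $Q'$ and $u\in\mathcal P_k$, we have $|u|\ge\frac12\|u\|_{\infty,Q'}$ on a subset of $Q'$ of measure at least $ck^{-2d}$.

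### 4.1 Proofs of theorems

#### 4.1.1 Proof of Theorem 1

By Lemma 3, $\mathbb E|\hat M-M|\le B^{CD}n^{-1/2}=o(\lambda)$. So, with probability tending to one,
$$M+\lambda I\preceq\hat M+2\lambda I\preceq M+3\lambda I.$$
Write $\Psi=\mathbf c^\top\mathbf t$. The Cauchy–Schwarz inequality and the definition of $\check m$ give
$$\Psi(x,\check m(x))^2\le\mathbf c^\top(M+3\lambda I)\mathbf c\;\hat q(x,m(x)).$$
Moreover,
$$\int\hat q(x,m(x))f_X(x)\,dx=\operatorname{tr}\big(M(\hat M+2\lambda I)^{-1}\big)\le\dim\mathcal P_{3D,J}.$$
This proves the oracle inequality.

For $m\in\mathcal G$, take $\Psi$ from (R2) and the set $E$ from Lemma 2. Put $g=\check m-S_Nm$ and $u=\bar m-S_Nm$. The oracle inequality, Lemma 2 and (2) give $\int_{Q_0\setminus E}g^2\lesssim\lambda$. The definition of $\bar m$ gives $\int_{Q_0}|u-g|\le\int_{Q_0}|g|$, and therefore
$$\int_{Q_0\setminus E}|u|-\int_{Q_0\cap E}|u|\le2\int_{Q_0\setminus E}|g|\lesssim\sqrt\lambda .$$
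By Markov's inequality, the left side is at least $(cN^{-2d}-2N^{-2d-1})\|u\|_{\infty,Q_0}$. Hence $\|\bar m-m\|_{\infty,Q_0}\lesssim\sqrt\lambda$, and (1) concludes. ∎

#### 4.1.2 Proof of Theorem 2

Condition (R1) holds for large $B$ because $m\in\mathcal A_\rho$.

For (R3), fix $1+d(d+1)/2$ distinct points of $Q$. Polynomials can take arbitrary gradients at these points, so the gradients of $m$ there form a nondegenerate Gaussian vector. The determinant of the values of the functions in (R3) at these points is a nonzero polynomial in this vector. It is therefore almost surely nonzero.

It remains to prove (R2). Put $h=S_Nm$. We first divide $h$ by the polynomials $T_D(x_l)$. In one variable,
$$T_k=2T_DT_{k-D}-T_{|k-2D|}\qquad(k>D).$$
By iteration, each $T_k$ with $k\ge D$ equals $T_D$ times a quotient, plus a remainder that is $0$ or $\pm T_i$ with $i<D$. The quotient is a combination of $T_0,\dots,T_{k-D}$ with coefficients bounded by $2$. Apply this in $x_1$, then to the remainder in $x_2$, and so on. We obtain
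$$h=P+\sum_{l=1}^dT_D(x_l)u_l,\qquad P\in\mathcal P_D,\quad u_l\in\mathcal P_N,\quad\|u_l\|_\rho\le C\rho_l^{-D}.$$

Let $\mathcal E$ be the subspace given by Proposition 1. The requirements $S_N(vu_l)\in\mathcal E$, $l=1,\dots,d$, impose fewer than $r^d=\dim\mathcal P_r$ linear conditions on $v\in\mathcal P_r$. Choose a solution with $\|v\|=1$. Then $\|v\|_\rho\le e^{Cr}$.

Proposition 1 provides polynomials $\phi_l=\sum_j\phi_{lj}(x)y^j\in\mathcal P_{2D,J}$ such that
$$S_N\big(vu_l-\phi_l(\cdot,h)\big)=0,\qquad\sum_j\|\phi_{lj}\|_\rho\le e^{Cr}\rho_l^{-D}\le e^{-cD}.$$
Define
$$\Psi=v\cdot(y-P)-\sum_lT_D(x_l)\phi_l\ \in\ \mathcal P_{3D,J}.$$
Since $\|m-P\|\le e^{-cD}$, we have $\|\Psi-v\cdot(y-m)\|\le Ce^{-cD}\le\zeta$.

Next,
$$\Psi(\cdot,h)=\sum_lT_D(x_l)\big(vu_l-\phi_l(\cdot,h)\big).$$
Each bracket has $\|\cdot\|_\rho$-norm at most $C^Je^{-cD}\le1$ and is annihilated by $S_N$. Its sup-norm is therefore at most $e^{-cN}$. Replacing $h$ by $m$ changes $\Psi(\cdot,h)$ by at most $C^J\|m-h\|_\infty\le e^{-cN}$. Thus $\|\Psi(\cdot,m)\|_\infty\le Ce^{-cN}\le\zeta^B$. ∎

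#### 4.1.3 Proof of Theorem 3

For large $n$ the true parameter $\theta$ is a candidate. Hence
$$\|\Lambda_{\hat\theta}-\Lambda_\theta\|_*\le2\|\Lambda_n-\Lambda_\theta\|_*+1/n.$$
Proposition 2 and (1) give
$$\|\hat m-m\|_{\infty,Q_0}^2+|\hat\Sigma-\Sigma|+|\hat s^2-\operatorname{Var}\varepsilon|\le B^{CD}\big(\|\Lambda_n-\Lambda_\theta\|_*+1/n\big).$$
By Lemma 3, the $L^q$-norm of the right side is at most $B^{C_qD}n^{-1/2}$. By (1), this is at most $\psi_n^2$ for large $n$. ∎

#### 4.1.4 Proof of Theorem 4

Let $\Gamma$ be the covariance of $(\delta,\varepsilon)$. For $z,a\in\mathbb R^{d+1}$, put $K_z(a)=\exp(z^\top\Gamma^{-1}a-\frac12a^\top\Gamma^{-1}a)$. Let $K_z^{(i)}$ be its $i$th derivative in the last coordinate of $a$. The density of $(W,Y)$ with respect to $N(0,\Gamma)$ is
$$\ell_m(z)=\int K_z(x,m(x))f_X(x)\,dx\ \ge\ e^{-C(1+|z|)}.$$
We use three facts.

(a) If $|\ell_{m'}-\ell_m|\le o(n^{-1/2})e^{C(1+|z|)}$, the $\chi^2$ divergence is $o(1/n)$. The total variation distance between the two $n$-samples then tends to zero.

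(b) Since $\mathcal A_\rho$ is a Banach algebra, $\|K_z^{(i)}(\cdot,m)\|_\rho\le e^{C(1+|z|)}$ for fixed $i$ and $m\in\mathcal A_\rho$.

(c) Shifting $\Pi$ by a polynomial $u$ moves it in total variation by at most $|u|_\Pi$, where $|u|_\Pi^2=\tau^{-2}\sum u_\alpha^2\rho^{2\alpha}(1+|\alpha|)^{2\beta}$. Also $\sum u_\alpha^2\le2^d\|u\|_\infty^2$, by Parseval's identity.

*Part (i).* Let $R=n^{1/4}$ and $\epsilon_n=n^{-1/4}(\log n)^{-\beta-1}$. By counting dimensions, there is a nonzero $u\in\operatorname{span}\{T_\alpha:\rho^\alpha\le\rho_1R\}$ that is orthogonal in $L^2(f_X)$ to every $T_\alpha$ with $\rho^\alpha\le R$. Scale it so that $\|u\|_\infty=3\epsilon_n$. Then $|u|_\Pi\le C/\log n$.

For a fixed integer $j$, Taylor's formula, orthogonality and (b) give
$$|\ell_{m+ju}-\ell_m|\le(\epsilon_n/R+\epsilon_n^2)\,e^{C(1+|z|)},$$
so (a) applies. Let $\pi_n$ be the integral in the statement. By (c), (a) and dominated convergence,
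$$\pi_n=\int\mathbb P_m(\|\tilde m_n-m-ju\|_\infty\le\epsilon_n)\,d\Pi(m)+o(1).$$
These events are disjoint for $j=1,\dots,k$. Hence $\limsup\pi_n\le1/k$ for every $k$.

*Part (ii).* Fix $c>0$ and $n_0$. The set
$$\mathcal S=\{m:\mathbb E_m(\|\tilde m_n-m\|_\infty\wedge1)\le n^{-2c}\text{ for all }n\ge n_0\}$$
is closed, and countably many such sets cover the set in the statement. Suppose that $\mathcal S$ contains a ball. We may center the ball at a polynomial $P$.

Fix an integer $k>1/(2c)$ and put $K=\lceil\kappa\log n\rceil$. The Borsuk–Ulam theorem gives a nonzero $u\in\mathcal P_{(k+1)K}$ such that $u^i$ is orthogonal to $\mathcal P_K$ in $L^2(f_X)$ for every odd $i<k$. Scale it so that $\|u\|_\infty=n^{-c}$. For a small fixed $\kappa>0$ we have $\|u\|_\rho\to0$, so $P\pm u\in\mathcal S$ for large $n$.

In the Taylor expansion of $\ell_{P+u}-\ell_{P-u}$, the even terms cancel. Since $P$ is a polynomial, (b) also holds with all radii equal to $e^{1/\kappa}$. By orthogonality, each odd term of order less than $k$ is then at most $n^{-1}e^{C(1+|z|)}$. The remainder is at most $n^{-ck}e^{C(1+|z|)}$.

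By (a) and Le Cam's two-point bound, one of the risks at $P\pm u$ is at least $n^{-c}/3$ for large $n$. This contradicts $P\pm u\in\mathcal S$.

*Part (iii).* Put $R_n(m)=\mathbb E_m\|\tilde m_n-m\|_\infty$, and define $\mathcal S$ as above with this risk. Take $u\in\mathcal P_{K+1}$ orthogonal to $\mathcal P_K$ in $L^2(f_X)$, with $u(x_0)=\|u\|_\infty=n^{-c}$. For small $\kappa$ we have $|u|_\Pi\to0$.

As in part (ii), $|\mathbb E[u(X)\mid W]|\le n^{-1}e^{C(1+|W|)}$. So the event $\Omega=\{\sum_i\mathbb E[u(X_i)\mid W_i]^2\le1\}$ has probability at least $1/2$ for large $n$. Let $w$ be the vector of weights at $x_0$. The $X_i$ are independent given the $W_i$, so on $\Omega$,
$$\mathbb E\Big[\Big|\sum_iw_iu(X_i)\Big|\ \Big|\ W_1,\dots,W_n\Big]\le2|w|.$$
The Gaussian term $\sum_iw_i\varepsilon_i$ forces $\mathbb E|w|\le CR_n(m)$, with $C$ independent of $m$.

Couple the samples under $m$ and $m+ju$, $j\ge1$. Their errors at $x_0$ differ by $j(\sum_iw_iu(X_i)-u(x_0))$. Integrating over $\Omega$ gives, for every $m$,
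$$n^{-c}\le C\big(R_n(m)+R_n(m+ju)\big).$$
For large $n$ the sets $\mathcal S-ju$, $j=1,\dots,k$, are therefore disjoint. By (c), $\Pi(\mathcal S)\le1/k$ for every $k$. ∎

### 4.2 Statements and proofs of auxiliary results

#### 4.2.1 Statements and proofs of propositions

The first proposition shows that polynomials of degree about $D$ in $(x,m(x))$ stably reproduce most of the much larger space $\mathcal P_N$.

**Proposition 1.** *For $\Pi$-almost every $m$ and all large $B$, there is a subspace $\mathcal E\subset\mathcal P_N$ of codimension less than $r^d/d$ with the following property. For each $g\in\mathcal E$ there is $\phi=\sum_j\phi_j(x)y^j\in\mathcal P_{2D,J}$ such that*
$$S_N\big(\phi(\cdot,S_Nm)\big)=g,\qquad\sum_j\|\phi_j\|_\rho\le e^{2r}\|g\|_\rho .$$

**Proof.** Let $e_\alpha$ be the multiple of $T_\alpha$ with leading term $\prod_l(2x_l/\rho_l)^{\alpha_l}$. Then $1\le\|e_\alpha\|_\rho\le2^d$. Also, $e_\alpha e_{\alpha'}$ equals $e_{\alpha+\alpha'}$ plus a combination of $e_\gamma$ with $|\gamma|<|\alpha+\alpha'|$.

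By Lemma 1, there is a set $I$ of $N^d$ pairs $(\alpha,j)$, with all $\alpha_l<2D$ and $j<J$, such that the elements $z^\alpha w^j$ form a basis of $\mathbb R[z]/(z_1^N,\dots,z_d^N)$. Their matrix $\mathbf C$ in the monomial basis is invertible with integer entries. Hence $|\det\mathbf C|\ge1$.

For $h\in\mathcal P_N$, let $\mathbf M(h)$ be the square matrix whose column $(\alpha,j)\in I$ lists the coordinates of $S_N(e_\alpha h^j)$ in the basis $(e_\gamma)$.

*Step 1: one large determinant.* With $k_l$ as in Lemma 1 and $t\in\mathbb C$, put
$$h_t=\sum_l2(t/\rho_l)^{k_l}T_{k_l}(x_l).$$
Expand $e_\alpha h_t^j$ into products of basis elements. A product with leading index $\alpha'$ carries the factor $t^{|\alpha'|-|\alpha|}$. Besides $e_{\alpha'}$, it contains only $e_\gamma$ with $|\gamma|<|\alpha'|$. Consequently, as $t\to0$,
$$\mathbf M(h_t)_{\gamma,(\alpha,j)}=t^{|\gamma|-|\alpha|}\big(\mathbf C_{\gamma,(\alpha,j)}+O(t)\big).$$
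The lowest nonzero coefficient of the polynomial $t\mapsto\det\mathbf M(h_t)$ is thus $\det\mathbf C$. By Cauchy's estimate, $|\det\mathbf M(h_t)|\ge1$ for some $t$ with $|t|=1$.

*Step 2: the random determinant.* The function $\Delta(\xi)=\det\mathbf M(S_Nm)$ is a real polynomial of degree at most $k=JN^d$ in $N^d$ standard Gaussian variables. The value $S_Nm=h_t$ from Step 1 corresponds to a complex vector $\xi^*$ whose coordinates are bounded by $CN^\beta$.

Expand $\Delta$ in orthonormal Hermite polynomials. There are at most $(N^d+1)^k$ terms. The univariate Hermite polynomial of degree $i$ is $\mathbb E(z+\mathrm iZ)^i/\sqrt{i!}$, with $Z\sim N(0,1)$, so its modulus is at most $(|z|+\sqrt i)^i$. By the Cauchy–Schwarz inequality,
$$1\le|\Delta(\xi^*)|\le B^{Ck}\|\Delta\|_{L^2}.$$
The Carbery–Wright inequality with $t=1/(kB^2)$ gives $\Pi(|\Delta|<B^{-Ck})\le C/B^2$. By the Borel–Cantelli lemma, almost surely
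$$|\Delta|\ge B^{-CJN^d}\quad\text{for all large }B.$$

*Step 3: few small singular values.* The columns of $\mathbf M(S_Nm)$ have $\ell^1$-norm at most $2^d(1+\|m\|_\rho)^J$. So all its singular values are at most $B^{CJ}$. If $\nu$ of them are below $e^{-r}$, then
$$B^{-CJN^d}\le e^{-r\nu}B^{CJN^d}.$$
Since $JN^d/r=2r^d/B$, this gives $\nu\le Cr^d(\log B)/B<r^d/d$.

Let $\mathcal E$ be spanned by the left singular vectors of the other singular values. Each $g\in\mathcal E$ has a preimage $(c_{\alpha j})$ of $\ell^1$-norm at most $N^{d/2}e^r\|g\|_\rho$. The polynomial $\phi=\sum c_{\alpha j}e_\alpha y^j$ has the required properties. ∎

The second proposition is a deterministic stability bound.

**Proposition 2.** *Let the true parameter $\theta$ satisfy (A1)–(A3), with $m\in\mathcal G$. For all large $B$ and every candidate $\tilde\theta$,*
$$\|\tilde m-m\|_{\infty,Q_0}^2+|\tilde\Sigma-\Sigma|+|\operatorname{Var}\tilde\varepsilon-\operatorname{Var}\varepsilon|\le B^{CD}\big(\|\Lambda_{\tilde\theta}-\Lambda_\theta\|_*+\zeta^B\big).$$

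**Proof.** *Step 1: reduction to the latent laws.* Let $\mu$ and $\tilde\mu$ be the laws of $(X,m(X))$ and $(\tilde X,\tilde m(\tilde X))$. Let $\mathcal N$ and $\tilde{\mathcal N}$ be the two noise operators, and put $A=\Sigma-\tilde\Sigma$. On polynomials of degree at most $J^*$ in $y$,
$$\mathcal R:=\mathcal N\tilde{\mathcal N}^{-1}=e^L\,b(\partial_y),\qquad L=\tfrac12\sum_{k,l}A_{kl}\partial_k\partial_l,\qquad b(t)=1+\sum_{j=2}^{J^*}\frac{b_jt^j}{j!}.$$
Here $b$ is the truncated quotient of the formal moment series of $\varepsilon$ and $\tilde\varepsilon$. In particular, $b_2=\operatorname{Var}\varepsilon-\operatorname{Var}\tilde\varepsilon$.

By Lemma 3, with $\eta=B^{CD}\|\Lambda_{\tilde\theta}-\Lambda_\theta\|_*+\zeta^B$,
$$|\tilde\mu(F)-\mu(\mathcal RF)|+|\mu(F)-\tilde\mu(\mathcal R^{-1}F)|\le\eta\|F\|\qquad(F\in\mathcal V).\tag{4}$$
The quantity to be bounded is always at most $e^{3B}\le B^D\zeta$. We may therefore assume $\eta\le\zeta$.

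Put $\vartheta_2=|A|+|b_2|$, $\vartheta_j=|b_j|$ for $j\ge3$, and $\Theta_j=\max_{2\le i\le j}\vartheta_i$. Lemma 3 and (3) give $\Theta_{J^*}\lesssim1$.

We record the first-order part of $\mathcal R-I$. For $k$ to be chosen, put
$$p=S_km,\quad\tilde p=S_k\tilde m,\quad u=p-\tilde p,\quad\mathcal L=L+b(\partial_y)-I,$$
$$U_2=b_2+\nabla p^\top A\nabla p,\qquad U_j=b_j\quad(j\ge3).$$
For a polynomial $H(x)$ and $j\ge2$, writing $y-\tilde p=(y-p)+u$ gives
$$\mathcal L\big[H(y-p)^{j-1}(y-\tilde p)\big]\Big|_{y=p}=HU_j+\begin{cases}-\nabla(Hu)^\top A\nabla p-Hu\,Lp,&j=2,\\ HuU_{j-1},&j\ge3.\end{cases}\tag{5}$$
By analyticity, (R3) holds on $Q_0$, and $\nabla S_km\to\nabla m$ uniformly. So, for large $k$,
$$\|U_j\|_{L^2(Q_0)}\ge c\vartheta_j,\qquad\|U_j\|_\infty\le C\vartheta_j.\tag{6}$$

*Step 2: a crude bound on $A$.* Let $\mathbf e$ be a unit eigenvector of $A$ with eigenvalue $\sigma>0$. For $F=(\mathbf e^\top x)^{2D}$ we have $\|F\|\le d^D$ and, with $Z\sim N(0,1)$,
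$$\mathcal RF=\mathbb E(\mathbf e^\top x+\sqrt\sigma Z)^{2D}\ge\sigma^DD!.$$
By (4), $\sigma^DD!\le2d^D$. Negative eigenvalues are treated in the same way with $\mathcal R^{-1}$. Hence $|A|\le C/D$.

*Step 3: an exponentially small bound on $A$.* Put
$$a=\max(|A|,\zeta^{1/2})\le1/B,\qquad k=\lceil2\log B\,\log(1/a)\rceil.$$
Then $\log B\le k\le\min(D,3\log^2(1/a))$. In this step, $O^*$ hides a factor $k^C$. Note that $k^Ca^c\to0$ uniformly as $B\to\infty$.

By (2), $\|m-p\|+\|\tilde m-\tilde p\|=O^*(a^2)$. Also $\eta\le a^2$. On polynomials of degree at most $4k$ in each $x_l$, we have $L=O^*(a)$ and $e^L=I+L+O^*(a^2)$.

Apply (4) to $F=u\cdot(y-\tilde p)$, on which $b(\partial_y)$ acts trivially. We have
$$\tilde\mu(F)=O^*(a^2),\qquad\mu(\mathcal RF)=\int u^2f_X+O^*(a).$$
Thus $\int u^2f_X=O^*(a)$.

On a line parallel to an axis, $u$ has at most $k$ monotone pieces. Its variation over the part of the line where $|u|\le t$ is therefore at most $2kt$. Since $f_X$ is bounded,
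$$\int|\partial_lu|f_X\le Ckt+t^{-2}\|\partial_lu\|_\infty\int u^2f_X.$$
Taking $t=a^{1/3}$ yields
$$\int(|u|+|\nabla u|)f_X=O^*(a^{1/3}).\tag{7}$$

Now let $F=H(y-p)(y-\tilde p)$, with $H\in\mathcal P_{2k}$ and $\|H\|=O^*(1)$. Both $\mu(F)$ and $\tilde\mu(F)$ are $O^*(a^2)$, so (4) gives
$$\mu(\mathcal RF-F)=O^*(a^2),\qquad\text{where }\mathcal RF=e^L(F+b_2H).$$
The choice $H=1$ shows that $b_2=O^*(a)$. It follows that $\mathcal RF-F=\mathcal LF+O^*(a^2)$. By (5) and (7),
$$\int HU_2f_X=O^*(a^{4/3}).$$
If $\vartheta_2\ne0$, take $H=U_2/\vartheta_2$. Then (6) gives $|A|\le\vartheta_2=O^*(a^{4/3})<a$.

In all cases we conclude that $a=\zeta^{1/2}$ and $k=D$. We keep this value of $k$. We have shown that
$$|A|\le\zeta^{1/2},\qquad\int(|u|+|\nabla u|)f_X\lesssim\zeta^{1/6}.\tag{8}$$

*Step 4: contraction.* Let $2\le i\le J^*$. On $\mathcal P_{10DJ^*,i}$ we have $\|L\|\le B^C|A|\le1$ and $\|b(\partial_y)-I\|\le2^i\Theta_i$. So, on this space,
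$$\|\mathcal R-I\|\lesssim\Theta_i,\qquad\|\mathcal R-I-\mathcal L\|\lesssim\zeta^{1/2}\Theta_i.\tag{9}$$

Let $(v,\Psi)$ and $(\tilde v,\tilde\Psi)$ be given by (R2) for $m$ and $\tilde m$. Fix $2\le j\le J^*-2J$ with $\vartheta_j\ne0$. Put $G=v\tilde vU_j/\vartheta_j\in\mathcal P_{3D}$ and
$$F=G\,\Psi\tilde\Psi\,S_D\big[(y-m)^{j-2}\big]\in\mathcal V,\qquad F_1=Gv\tilde v\,(y-p)^{j-1}(y-\tilde p).$$
The weighted norm in (R1) is submultiplicative. So (R1), (R2) and (3) give $\|F\|\lesssim1$ and $\|F-F_1\|\lesssim\zeta$.

The polynomial $F$ almost vanishes on both graphs, so that $|\mu(F)|+|\tilde\mu(F)|\lesssim\zeta^B$. By (4), $|\mu(\mathcal RF-F)|\lesssim\eta$. Both $F$ and $F_1$ have degree at most $j+2J$ in $y$, and (9) gives
$$|\mu(\mathcal LF_1)|\lesssim\eta+\zeta^{1/2}\Theta_{j+2J}.$$

Evaluating $\mathcal LF_1$ at $y=p$ rather than at $y=m$ changes it by $\lesssim\zeta\Theta_j$. Hence (5) and (8) imply
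$$\vartheta_j^{-1}\int(v\tilde vU_j)^2f_X\lesssim\eta+\zeta^{1/6}\Theta_{j+2J}.$$
By Lemma 2, $|v\tilde v|\ge B^{-Cr}$ outside a set of measure at most $2N^{-2d-1}$. With (6) and (A1), the left side is therefore at least $B^{-Cr}\vartheta_j$. Using (3), we obtain
$$\Theta_j\le\zeta^{1/7}\Theta_{j+2J}+B^{Cr}\eta\qquad(2\le j\le J^*-2J).$$
Since $2J+14BJ\le J^*$, we can iterate this $7B$ times, starting from $j=2J$. The result is
$$\Theta_{2J}\le\zeta^B\Theta_{J^*}+2B^{Cr}\eta\lesssim\eta.\tag{10}$$
This proves the bounds on the covariance and the variance.

*Step 5: the regression function.* Apply (4), (9) and (10) to $\tilde\Psi^2\in\mathcal P_{6D,2J}$. Since $\tilde\mu(\tilde\Psi^2)\le\zeta^{2B}$, we get
$$\int\tilde\Psi(x,m(x))^2f_X(x)\,dx\lesssim\eta.$$
Let $E$ be the set of Lemma 2 for $\tilde m$. That lemma and (2) give
$$\int_{Q_0\setminus E}\big(S_N(m-\tilde m)\big)^2\lesssim\eta.$$
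By Markov's inequality, the integral is at least $cN^{-2d}\|S_N(m-\tilde m)\|^2_{\infty,Q_0}$. Another use of (2) gives $\|m-\tilde m\|_{\infty,Q_0}^2\lesssim\eta$. ∎

#### 4.2.2 Appendix

**Lemma 1.** *Let $k_l=N/B^{d+1-l}$ and $w=\sum_{l=1}^dz_l^{k_l}$. The elements $z^\alpha w^j$, with all $\alpha_l<2D$ and $j<J$, span $\mathbb R[z]/(z_1^N,\dots,z_d^N)$.*

**Proof.** Put $u_l=z_l^{k_l}$, $w_l=u_l+\dots+u_d$ and $w_{d+1}=0$. Since $u_l^{B^{d+1-l}}=0$, we have $w_l^{s_l}=0$ for $s_l=2B^{d+1-l}$.

We show by downward induction on $l$ that the subalgebra generated by $z_l,\dots,z_d$ is spanned by the elements $z_l^{\alpha_l}\cdots z_d^{\alpha_d}w_l^j$, with $\alpha_i<2D$ and $j\ge0$. This is trivial for $l=d+1$.

Assume the claim for $l+1$. The subalgebra is then spanned by the elements
$$z_l^a\,u_l^i\,w_{l+1}^j\,z_{l+1}^{\alpha_{l+1}}\cdots z_d^{\alpha_d},\qquad a<k_l.$$
Substitute $w_{l+1}=w_l-u_l$. The monic relation $(u_l-w_l)^{s_{l+1}}=0$ reduces the degree in $u_l$ below $s_{l+1}$. The exponent of $z_l$ is then less than $k_ls_{l+1}=2D$, which completes the induction.

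Finally, $w^J=w_1^{s_1}=0$. ∎

**Lemma 2.** *Let $h\in\mathcal G_B$, with $v$ and $\Psi$ as in (R2). There is a set $E\subset Q$ of measure at most $N^{-2d-1}$ such that, for $x\in Q\setminus E$ and $|y|\le\log B$,*
$$|v(x)|\ge B^{-Cr},\qquad|y-h(x)|\lesssim|\Psi(x,y)|+\zeta^B.$$

**Proof.** We have $1=\|v\|\le(2r)^d\|v\|_\infty$. By Markov's inequality, $\|v\|_{L^2(Q)}\ge B^{-C}$. The Carbery–Wright inequality for the uniform law, with degree $dr$ and $t=B^{-C}$, gives the set $E$ and the first bound.

For $x\notin E$ and $|y|\le\log B$, (R2) and (3) give
$$|\partial_y\Psi(x,y)-v(x)|\le J(\log B)^J\zeta\le|v(x)|/2.$$
The mean value theorem between $y$ and $h(x)$ gives the second bound. ∎

**Lemma 3.** *For every candidate, the noise operator and its inverse have norm at most $B^{CD}$ on $\mathcal V$. The coefficients in the proof of Proposition 2 satisfy $|b_j|\le e^{CBJ^*}$. For any bounded true $m$ and $q\ge1$,*
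$$\big(\mathbb E\|\Lambda_n-\Lambda_\theta\|_*^q\big)^{1/q}\le B^{C_qD}n^{-1/2}.$$

**Proof.** The noise operator is the product of an operator in $x$ and an operator in $y$. The first is $I+\sum_{k=1}^{10dD}\mathcal D_k$, where $\mathcal D_k=\mathbb E(\delta^\top\nabla)^k/k!$. On $\mathcal V$ we have $\|\partial_l\|\le(10D)^2$, and $\mathbb E|\delta|^k\le B^{Ck}$ in this range of $k$. Hence $\|\mathcal D_k\|\le B^{Ck}$.

The inverse is the sum of the products $\pm\mathcal D_{k_1}\cdots\mathcal D_{k_i}$ with $k_1+\dots+k_i\le10dD$. There are at most $2^{10dD}$ of them, so the inverse has norm at most $B^{CD}$.

In the variable $y$, the $j$th noise moment is at most $e^{Bj}$ for $j\le J^*$. The same expansion bounds the $j$th coefficient of the reciprocal moment series by $(2e^B)^j$. So the operator in $y$, its inverse and the $b_j$ are all bounded by $e^{CBJ^*}\le B^{CD}$.

Finally, $\|\Lambda_n-\Lambda_\theta\|_*$ is the largest modulus among at most $B^C$ centered empirical means of the variables $T_\alpha(W)Y^j$. Since $|T_k(w)|\le(1+2|w|)^k$, (A3) bounds their $L^{q\vee2}$-norms by $B^{C_qD}$. The Marcinkiewicz–Zygmund inequality concludes. ∎
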